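# THE MIXING TIME FOR ASYMMETRIC SIMPLE EXCLUSION IN THREE OR MORE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We study the exclusion process in $\mathbf Z^d/L\mathbf Z^d$, $d\ge3$, with arbitrary finite-range jump rates and a positive density of particles. For almost every choice of rates we prove a cutoff at time $\frac{d-2}{2\lambda}L^2\log L$, where $\lambda$ is the first eigenvalue of the Green–Kubo diffusion operator. For rates of mean zero, and more generally whenever a slowest Fourier mode is orthogonal to the drift, we prove a cutoff at time $\frac{d}{2\lambda}L^2\log L$. For the remaining rates we find the mixing time to within a factor $1+2/d$. The change from $d$ to $d-2$ is caused by shocks. The proof follows the logarithm of the density of the chain along a single trajectory.

**1. Introduction.** Fix $d\ge3$ and a finitely supported function $p:\mathbf Z^d\setminus\{0\}\to[0,\infty)$ whose support generates $\mathbf Z^d$ as a group. Place $k$ indistinguishable particles on distinct sites of $\mathbf Z^d/L\mathbf Z^d$. In the *exclusion process with rates $p$*, a particle at $x$ jumps to $x+z$ at rate $p(z)$, provided that $x+z$ is empty. The vector $v=\sum_z zp(z)$ is the *drift*.

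The uniform distribution $\mathcal U$ on configurations is stationary for every $p$, but it is reversible only for symmetric $p$. Writing $P^t$ for the transition kernel and $\|\cdot\|$ for total variation distance, let

$$\tau_{\rm mix}(\varepsilon)=\inf\{t:\|P^t(\eta,\cdot)-\mathcal U\|\le\varepsilon\text{ for all }\eta\}.\tag{1}$$

Throughout, $L\to\infty$ and $k/L^d\to\rho\in(0,1)$. There is a *cutoff* if the leading term of (1) is the same for all $\varepsilon\in(0,1)$.

The symmetric case is well understood. Yau's log Sobolev inequality [20] gives the bound $O(L^2\log L)$, and Morris [16] found the correct order $L^2\log k$ for all $k\le L^d/2$. Lacoin [10] proved cutoff on the circle. Cutoff in higher dimensions was proved recently by Chen [1], who also found the profile, and by Hermon, Kozma and Salez [6], who treat a large class of symmetric rates.

For asymmetric rates, the sharp results we know of are one-dimensional. There is a cutoff on the segment (Labbé and Lacoin [9]), and there is none for the totally asymmetric process on the circle (Schmid and Sly [18]). In higher dimensions the log Sobolev bound $O(L^2\log L)$ still applies, because it involves only the symmetric part of the generator. The sharper methods do not: the equation for the mean density is no longer closed, and the explicit eigenfunctions behind Wilson's lower bound [19] are in general unavailable.

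To state our result we need the decay rates of the Fourier modes. Put $\chi=\rho(1-\rho)$, let $\tau_x$ denote translation by $x$, and for $\xi\in\mathbf Z^d$ let

$$w_\xi=\sum_zp(z)(\xi\cdot z)(\eta_0-\rho)(\eta_z-\rho).$$

For the process $\eta(t)$ on $\mathbf Z^d$, started from the Bernoulli measure of density $\rho$, define

$$\lambda_\xi=2\pi^2\sum_zp(z)(\xi\cdot z)^2+\frac{4\pi^2}{\chi}\lim_{s\downarrow0}\int_0^\infty e^{-st}\sum_x{\rm Cov}\big(w_\xi(\eta(0)),\tau_xw_\xi(\eta(t))\big)\,dt.\tag{2}$$

The limit exists and is finite and nonnegative for $d\ge3$ [11, 13]. Thus $\lambda_\xi=4\pi^2\,\xi\cdot D\xi$, where $D$ is the positive definite Green–Kubo matrix. Set

$$\lambda=\min_{\xi\ne0}\lambda_\xi,\qquad \lambda_\perp=\min\{\lambda_\xi:\xi\ne0,\ \xi\cdot v=0\},$$

with $\lambda_\perp=\infty$ if the last set is empty. We prove (Theorem 5) that for every $\varepsilon\in(0,1)$,

$$\max\Big\{\frac{d-2}{2\lambda},\frac d{2\lambda_\perp}\Big\}-o(1)\ \le\ \frac{\tau_{\rm mix}(\varepsilon)}{L^2\log L}\ \le\ \frac{d-2}{2\lambda}+\frac1{\lambda_\perp}+o(1).\tag{3}$$

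The two sides agree when $\lambda_\perp=\infty$, that is, when the coordinates of $v$ are rationally independent. This holds for Lebesgue almost every $p$ with a given support. They also agree when $\lambda_\perp=\lambda$, which includes every $p$ with $v=0$. Table 1 compares (3) with the earlier bounds.

TABLE 1. *Asymptotics of $\tau_{\rm mix}(\varepsilon)/(L^2\log L)$*

| Rates | Earlier | New |
|---|---|---|
| symmetric | $d/2\lambda$ | $d/2\lambda$ |
| $v=0$, or more generally $\lambda_\perp=\lambda$ | $O(1)$ | $d/2\lambda$ |
| $v$ rationally independent | $O(1)$ | $(d-2)/2\lambda$ |
| all others | $O(1)$ | determined within a factor $1+2/d$ |

For example, take nearest-neighbor rates with $p(e_i)+p(-e_i)=2$ for all $i$. If the drift is parallel to $e_1$, the integral in (2) vanishes for $\xi=e_2$. Then $\lambda_\perp=\lambda=4\pi^2$ and the constant is $d/8\pi^2$. An arbitrarily small change of the drift makes it rationally independent, and the constant drops to at most $(d-2)/8\pi^2$.

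We do not prove cutoff when $\lambda<\lambda_\perp<\infty$. We expect that the lower bound in (3) is then the truth.

Here is the heuristic behind (3). A density wave can be detected until its amplitude falls to $L^{-d/2}$. If $\xi\cdot v\ne0$ and the amplitude is much larger than $1/L$, the wave steepens into shocks and dissipates in time $o(L^2)$. So only the range from $1/L$ to $L^{-d/2}$ is crossed at the diffusive rate. If $\xi\cdot v=0$, no shocks form and the whole range from $1$ to $L^{-d/2}$ counts. On time intervals of order $L^2$, the amplitude $1/L$ was studied by Esposito, Marra and Yau [4], and profiles that are constant along the drift by Landim, Sued and Valle [12]. We must control all amplitudes, for a time of order $L^2\log L$.

Our main outside inputs are the fluctuation–dissipation theorem of Landim and Yau [13], in the finite-range form of Landim, Olla and Varadhan [11], and the log Sobolev inequality of Lee and Yau [14]. We also borrow several ideas. Proposition 8 is a two-scale inequality in the spirit of [5]. The flows of Section 4.3 are those of Jara and Menezes [7]. Proposition 11 is a form of the variance estimate in the nongradient method of Varadhan and Quastel (see [8], Chapter 7). The functional in Section 5.2 comes from the kinetic formulation of conservation laws [15], and Section 7 uses an invariant cone, as in the theory of inertial manifolds.

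**2. Fourier modes and information.**

2.1. *Notation.* Let $n=L^d$ and $\rho_L=k/n$. Constants $c,C>0$ may depend on $d,p,\rho$ and on their subscripts. All statements are for sufficiently large $L$. For frequencies, $|\xi|$ is the maximum norm.

Let $\eta^{xy}$ be $\eta$ with the values at $x$ and $y$ exchanged, and let $\nabla_{xy}f(\eta)=f(\eta^{xy})-f(\eta)$. The letter $e$ denotes a nearest-neighbor edge. The generator is

$$\mathcal G=\sum_{x,z}p(z)\eta_x(1-\eta_{x+z})\nabla_{x,x+z}.$$

*From now on the process $\eta(t)$ on the torus is speeded up by $L^2$*, so that its generator is $\mathcal L=L^2\mathcal G$. Its Dirichlet form satisfies

$$\mathcal E(u):=-\mathcal U[u\mathcal Lu]=\frac{L^2}4\sum_{x,z}p(z)\,\mathcal U[(\nabla_{x,x+z}u)^2]\ge cL^2\sum_e\mathcal U[(\nabla_eu)^2].\tag{4}$$

The inequality holds because a nearest-neighbor exchange is a product of boundedly many exchanges $(x,x+z)$ with $p(z)>0$.

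Write $\bar\eta_x=\eta_x-\rho_L$ on the torus and $\bar\eta_x=\eta_x-\rho$ on $\mathbf Z^d$, and let $\bar\eta_A=\prod_{x\in A}\bar\eta_x$. A polynomial in $\bar\eta$, such as $w_\xi$, is transferred from $\mathbf Z^d$ to the torus by keeping its coefficients. Put $c_\xi(x)=e^{-2\pi i\xi\cdot x/L}$, and for a local function $g$ define

$$[g]_\xi=n^{-1/2}\sum_xc_\xi(x)\tau_xg,\qquad Y_\xi=[\bar\eta_0]_\xi,\qquad V_K=\sum_{|\xi|\le K}|Y_\xi|^2.$$

On configurations with $k$ particles, $Y_0=0$. We write $Y_\xi(t)$ for $Y_\xi(\eta(t))$, and similarly for other functions.

We have $\mathcal GY_\xi=\sum_zp(z)(c_\xi(z)-1)[\eta_0(1-\eta_z)]_\xi$. Up to an additive constant, $\eta_0(1-\eta_z)$ equals $(1-\rho_L)\bar\eta_0-\rho_L\bar\eta_z-\bar\eta_0\bar\eta_z$. A Taylor expansion therefore gives, for fixed $\xi\neq0$,

$$\mathcal LY_\xi=-\big(i\omega_\xi+\lambda^0_\xi+O(1/L)\big)Y_\xi+2\pi iL[w_\xi]_\xi+\sum_{z:\,p(z)>0}O(1)[\bar\eta_0\bar\eta_z]_\xi.\tag{5}$$

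Here $\omega_\xi=2\pi L(1-2\rho_L)\,\xi\cdot v$, the number $\lambda_\xi^0$ is the first term of (2), and the $O(\cdot)$ terms are deterministic.

2.2. *The information process.* Start the chain from any distribution, and let $f_t$ be the density of $\eta(t)$ with respect to $\mathcal U$. Define

$$S_0=(\log L)^{d+1},\qquad H_t=\max\{S_0,\ \log f_t(\eta(t))\}.$$

We call the random variable $H_t\in[S_0,n]$ the *information* at time $t$. An event holds *with high probability* (w.h.p.) if it fails with probability $o(1/\log L)$, uniformly in the initial distribution. By the Markov property, such a statement can be applied at $O(\log L)$ deterministic times simultaneously.

The proof rests on three lemmas, which are proved in Sections 4 and 5. The first says that the information is carried by finitely many modes.

LEMMA 1. *There is a constant $C_0\ge1$ with the following properties. For every fixed $K$, w.h.p.,*

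$$V_K(0)\le C_0H_0.\tag{6}$$

*For every $T\ge2$, w.h.p.,*

$$H_T\le\max\{S_0,\ C_0H_0/T\}.\tag{7}$$

*For every $T\ge2$ and $\varepsilon>0$ there is a $K$ such that, w.h.p.,*

$$H_T\le\max\Big\{S_0,\ \varepsilon H_0+C_0\int_{T-1}^TV_K(t)\,dt\Big\}.\tag{8}$$

The second describes diffusive decay.

LEMMA 2. *Fix $\xi\ne0$, $T\ge2$ and $\varepsilon>0$. There is a $\delta>0$ such that the following holds w.h.p. If $H_0\le\delta L^{d-2}$, or if $\xi\cdot v=0$ and $H_0\le n/\log L$, then*

$$\big||Y_\xi(t)|^2-e^{-2\lambda_\xi t}|Y_\xi(0)|^2\big|\le\varepsilon H_0\qquad\text{for all }t\le T.$$

The third describes the effect of shocks.

LEMMA 3. *Fix $\xi$ with $\xi\cdot v\ne0$, $T\ge2$ and $\varepsilon>0$. There is a $\delta>0$ such that, w.h.p., if $H_0\ge\delta^{-1}L^{d-2}$, then*

$$\int_0^T|Y_\xi(t)|^2\,dt\le\varepsilon H_0.$$

**3. Main theorem.** Given $\theta>0$, define the finite sums

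$$X=\sum_{\xi\neq0:\ \lambda_\xi\le\theta}|Y_\xi|^2,\qquad X^\perp=\sum_{\xi\neq0:\ \lambda_\xi\le\theta,\ \xi\cdot v=0}|Y_\xi|^2.$$

LEMMA 4. *Fix $\theta>0$ and put $C_1=C_0e^{2\theta}$. For every sufficiently large $T$ there is a $\delta\in(0,1)$ such that, with $\beta=e^{-2\theta T}$, w.h.p.,*

$$H_T\le\tfrac14\beta H_0+C_1\max\{S_0,X(T)\}\qquad\text{if }H_0\le\delta L^{d-2},\tag{9}$$

$$H_T\le\tfrac14\beta H_0+C_1\max\{S_0,X^\perp(T)\}\qquad\text{if }\delta^{-1}L^{d-2}\le H_0\le n/\log L.\tag{10}$$

PROOF. Let $\theta'$ be the smallest $\lambda_\xi$ that exceeds $\theta$. Take $T$ so large that $C_0^2e^{-2\theta'(T-1)}\le\beta/12$. Apply (8) with $\varepsilon=\beta/12$, which fixes $K$.

For (9), use Lemma 2 on each $0<|\xi|\le K$. Up to an arbitrarily small multiple of $H_0$, the integral $\int_{T-1}^T|Y_\xi|^2dt$ is at most $e^{2\theta}|Y_\xi(T)|^2$ if $\lambda_\xi\le\theta$, and at most $e^{-2\theta'(T-1)}|Y_\xi(0)|^2$ otherwise. By (6), the modes of the second kind contribute at most $\beta H_0/12$ to (8). We choose the tolerance in Lemma 2 so that the errors contribute at most $\beta H_0/12$ as well.

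For (10), treat the modes with $\xi\cdot v=0$ in the same way, and use Lemma 3 for the others. □

THEOREM 5. *Let $d\ge3$, let $p$ be finitely supported with support generating $\mathbf Z^d$, and let $k/L^d\to\rho\in(0,1)$. Then (3) holds for every $\varepsilon\in(0,1)$. In particular,*

$$\tau_{\rm mix}(\varepsilon)\sim\frac{d-2}{2\lambda}L^2\log L\quad\text{if }\lambda_\perp=\infty,\qquad \tau_{\rm mix}(\varepsilon)\sim\frac d{2\lambda}L^2\log L\quad\text{if }\lambda_\perp=\lambda.$$

PROOF. The lower bounds are proved in Section 7. For the upper bound, fix $0<\theta_1<\lambda_\perp$ and $0<\theta_2<\lambda$. Choose $T\ge2C_0$ and $\delta$ so that Lemma 4 applies to both $\theta_1$ and $\theta_2$. Note that $X^\perp=0$ for $\theta=\theta_1$ and $X=0$ for $\theta=\theta_2$.

Observe the process at the first $O(\log L)$ multiples of $T$. With probability $1-o(1)$, the bounds (7), (9) and (10) hold at every step. On this event $H_{jT}$ is nonincreasing in $j$, and it passes through four stages.

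1. By (7), it falls below $n/\log L$ in time $O(\log\log L)$.
2. By (10), it then falls below $\delta^{-1}L^{d-2}$ in time at most $\theta_1^{-1}\log L+O(1)$.
3. By (7), it then falls below $\delta L^{d-2}$ in time $O(1)$.
4. By (9), it then falls to $O(S_0)$ in time at most $\frac{d-2}{2\theta_2}\log L+O(1)$.

So at a deterministic time $(\frac1{\theta_1}+\frac{d-2}{2\theta_2}+o(1))\log L$, the law of the chain is within $o(1)$ of a law with density at most $e^{O(S_0)}$, and hence with relative entropy $O(S_0)$.

For any finite chain, $\frac d{dt}{\rm Ent}(f_t)\le-2\mathcal E(\sqrt{f_t})$ [3]. By the log Sobolev inequality (12) below, relative entropy therefore decays at a rate bounded below. After a further time $O(\log\log L)$ it is $o(1)$. Apply Pinsker's inequality, restore the factor $L^2$, and let $\theta_1\uparrow\lambda_\perp$ and $\theta_2\uparrow\lambda$. □

**4. Estimates for the stationary process.**

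4.1. *Typical events.* Fix $T$ and let $S\in[S_0,2n]$. An event that depends on $L$, $S$ and the path in $[0,T]$ is *$S$-typical* if, for the stationary process, it fails with probability $O(e^{-2S})$.

The law of our process has density $f_0(\eta(0))$ with respect to the stationary law, and this density is at most $e^S$ on $\{H_0\le S\}$. Summing over $S=2^jS_0$ gives the following *transfer principle*: w.h.p., any fixed finite list of $S$-typical events holds for the value $S=2^jS_0$ that lies in $[H_0,2H_0)$.

Let $\mu$ be the Bernoulli measure of density $\rho_L$ on the torus, so that $\mathcal U\le(n+1)\mu$. The total jump rate is at most $CL^2n$. Hence the stationary process visits a set $B$ during $[0,T]$ with probability at most $(1+CTL^2n)\,\mathcal U(B)$. In particular, a set of $\mu$-measure at most $e^{-3S}$ is $S$-typically never visited.

LEMMA 6. *Let $A$ be a fixed finite nonempty set, and let $a_\zeta\ge0$ be deterministic weights indexed by $\zeta\in\mathbf Z^d/L\mathbf Z^d$. Then $S$-typically, at all times in $[0,T]$,*

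$$\sum_\zeta a_\zeta\big|[\bar\eta_A]_\zeta\big|^2\le C_A\Big(\sum_\zeta a_\zeta+S\max_\zeta a_\zeta\Big).$$

PROOF. Under $\mu$ the variables $Z_x=\bar\eta_{A+x}$ are centered and bounded by $1$. They split into at most $|A|^2$ classes, each consisting of independent variables. The inequalities of Hölder and Hoeffding give $\mu[e^{t\cdot Z}]\le e^{C_A\|t\|_2^2}$ for every real vector $t$.

The sum in the lemma is $Z\cdot MZ$, where $M$ is positive semidefinite with trace $\sum a_\zeta$ and norm at most $\max a_\zeta$. Let $N$ be a standard Gaussian vector and $s=c_A/\max a_\zeta$, with $c_A$ small. Then

$$\mu[e^{sZ\cdot MZ}]=\mathbf E\,\mu\big[e^{(2sM)^{1/2}N\cdot Z}\big]\le\mathbf E\,e^{2C_AsN\cdot MN}\le e^{4C_As\,{\rm tr}M}.$$

Now use Markov's inequality. □

Call a real function $W$ *admissible* if $\mathcal U[u^2W]\le\mathcal E(u)$ for all $u$. If $W_t$ is admissible and continuous in $t$, then for the stationary process

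$$\mathbf E\exp\int_{t_1}^{t_2}W_t(\eta(t))\,dt\le1.\tag{11}$$

Indeed, admissibility says that the Feynman–Kac evolution generated by $\mathcal L+W_t$ contracts $L^2(\mathcal U)$; see [8], Appendix 1. In particular, the integral in (11) is $S$-typically at most $2S$.

A *flow* is a family $g=(g_e)$ of complex functions with $g_e(\eta^e)=-g_e(\eta)$. We write

$${\rm div}\,g=\sum_eg_e,\qquad |g|^2=\sum_e|g_e|^2.$$

Our flows may depend continuously on time, and all of them will be bounded by a power of $L$.

LEMMA 7. *There is a constant $C$ such that $L\,{\rm div}\,g-C|g|^2$ is admissible for every real flow $g$. If $g$ is any flow, $b>0$ is deterministic, and $S$-typically $|g|\le b$ throughout $[0,T]$, then $S$-typically*

$$\sup_{t\le T}\Big|\int_0^tL\,{\rm div}\,g\,ds\Big|\le C_Tb\sqrt S+1.$$

PROOF. By antisymmetry, $\mathcal U[u^2g_e]=-\frac12\mathcal U[g_e\,(u(\eta)+u(\eta^e))\,\nabla_eu]$. The first claim follows from Young's inequality and (4).

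For the second, apply the first claim and (11) to the real and imaginary parts of $\pm(\sqrt S/b)g$. For each fixed $t$, outside an event of probability $4e^{-3S}$, the bound $|g|\le b$ on $[0,T]$ implies that the integral is at most $C_Tb\sqrt S$ in modulus. Take a union bound over a grid of polynomially many times, so fine that the integral changes by at most $1$ between grid points. □

4.2. *Decay of information.* For $\mathcal U[u^2]=1$, write ${\rm Ent}(u^2)=\mathcal U[u^2\log u^2]$. The next proposition is proved in Section 6.1.

PROPOSITION 8. *There is a constant $C$ such that, whenever $\mathcal U[u^2]=1$,*

$${\rm Ent}(u^2)\le C\mathcal E(u).\tag{12}$$

*Moreover, for each $\varepsilon>0$ there is a $K$ such that, for all such $u$,*

$${\rm Ent}(u^2)\le\varepsilon\mathcal E(u)+C\,\mathcal U[u^2V_K]+C_\varepsilon\log L.\tag{13}$$

PROOF OF LEMMA 1. Lemma 6 gives $V_K\le C((2K+1)^d+S)$, and (6) follows by the transfer principle.

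Let $I_t=\log f_t(\eta(t))$. For $0<t\le T$ we have $f_t>0$, and the stationarity of $\mathcal U$ gives $\mathbf E\,e^{I_T-I_t}=\mathcal U[f_T]=1$. By the inequalities of Jensen and Markov, w.h.p. $I_T$ exceeds its averages over $[1,T]$ and over $[T-1,T]$ by at most $\log L$.

For normalized $u$ we have $\mathcal U[u^2\log f_t]\le{\rm Ent}(u^2)$. Hence, by Proposition 8, both

$$C^{-1}\log f_t\qquad\text{and}\qquad\varepsilon^{-1}(\log f_t-CV_K-C_\varepsilon\log L)$$

are admissible. By (11) and the transfer principle, w.h.p.,

$$\int_1^TI_t\,dt\le4CH_0,\qquad\int_{T-1}^TI_t\,dt\le4\varepsilon H_0+C\int_{T-1}^TV_K\,dt+C_\varepsilon\log L.$$

Since $\log L=o(S_0)$, we obtain (7) and (8). □

4.3. *Nonlinear fields.* Let $q_m$ be the uniform distribution on $\{1,\dots,m\}^d$. For powers of two $\ell\le m$, there are weights $\Phi_i(y)$, vanishing unless $y,y+e_i\in\{1,\dots,m\}^d$, such that

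$$\sum_y(q_\ell-q_m)(y)\,\eta_y=\sum_{i,y}\Phi_i(y)(\eta_y-\eta_{y+e_i}),\qquad\sum\Phi^2\le C\ell^{2-d},\quad\sum|\Phi|\le Cm.\tag{14}$$

To see this, pass from $q_j$ to $q_{2j}$ one coordinate at a time and sum by parts. This gives $O(j^d)$ weights, each at most $j^{1-d}$. Then add over dyadic $j$, using the triangle inequality and $d\ge3$.

For a finite nonempty set $A$ disjoint from $\{1,2,\dots\}^d$, put

$$h_m^A=\bar\eta_A\sum_yq_m(y)\bar\eta_y,\qquad h_m=h_m^{\{0\}}.$$

Write $\hat q_m(\zeta)=\sum_yq_m(y)c_\zeta(y)$, with $\zeta\in(-L/2,L/2]^d$. Then

$$|\hat q_m(\zeta)|\le\prod_i\min\Big\{1,\frac L{2m|\zeta_i|}\Big\},\qquad|\hat q_m(\zeta)-1|\le\frac{Cm|\zeta|}L.\tag{15}$$

If $m/L$ is bounded below, it follows that $\sum_\zeta|\hat q_m(\zeta)|=O(\log^dL)=o(S_0)$. Fourier inversion gives

$$[h_m^A]_\xi=n^{-1/2}\sum_\zeta\hat q_m(-\zeta)\,Y_\zeta\,[\bar\eta_A]_{\xi-\zeta}.\tag{16}$$

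The strength of the nonlinearity is measured by

$$\kappa=L/\sqrt n=L^{-(d-2)/2}.$$

LEMMA 9. *For powers of two $\ell\le m\le L/2$ we have $[h_\ell^A-h_m^A]_\xi={\rm div}\,g$, where $S$-typically $|g|^2\le C_A(\ell^{2-d}+m^2S/n)$ throughout $[0,T]$. Furthermore, for fixed $\ell$ and any deterministic continuous $\varphi$ with $|\varphi|\le1$, $S$-typically*

$$\sup_{t\le T}\Big|\int_0^t\varphi(s)\,L[h_\ell^A]_\xi\,ds\Big|\le C_{A,T}\big(\ell^{1-d/2}+\kappa\sqrt S\big)\sqrt S.\tag{17}$$

PROOF. For $e=\{z,z+e_i\}$ let

$$g_e=(\eta_z-\eta_{z+e_i})\,n^{-1/2}\sum_xc_\xi(x)\Phi_i(z-x)\bar\eta_{A+x}.$$

The sum does not involve the endpoints of $e$, so $g$ is a flow. It has the required divergence by (14). By Parseval's identity,

$$|g|^2\le n^{-1}\sum_{i,\zeta}|\hat\Phi_i(\zeta)|^2\,\big|[\bar\eta_A]_{\xi+\zeta}\big|^2.$$

These weights have sum at most $C\ell^{2-d}$ and maximum at most $Cm^2/n$, so Lemma 6 gives the first claim.

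For (17), take $m\in(L/4,L/2]$ and apply Lemma 7 to $\varphi g$. The remaining term satisfies $L|[h_m^A]_\xi|\le C_A\kappa S$, by (16) and Lemma 6. □

Every monomial $\bar\eta_B$ with $|B|\ge2$ is a translate of some $h_1^A$: move the lexicographically largest point of $B$ to $(1,\dots,1)$. Dividing (17) by $L$, we find that $S$-typically

$$\sup_{t\le T}\Big|\int_0^t\varphi(s)[\bar\eta_B]_\xi\,ds\Big|\le C_{B,T}\big(L^{-1}+\sqrt{S/n}\big)\sqrt S.\tag{18}$$

**5. Diffusion and shocks.**

5.1. *Diffusive decay.* Let $E_\alpha$ denote expectation under the Bernoulli measure of density $\alpha$ on $\mathbf Z^d$. A local function has *degree at least two* if it is a linear combination of monomials $\bar\eta_B$ with $|B|\ge2$. With covariances taken under $E_\rho$, define for local $f$ and $g$

$$\langle\!\langle f,g\rangle\!\rangle=\sum_x{\rm Cov}(f,\tau_xg),\qquad\|f\|_1^2=\langle\!\langle f,-\mathcal Gf\rangle\!\rangle,\qquad\|g\|_{-1}=\sup_{\|f\|_1\le1}\langle\!\langle g,f\rangle\!\rangle.$$

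As in (4), $\|f\|_1^2$ is within constant factors of $\sum_iE_\rho\big[(\sum_x\nabla_{0,e_i}\tau_xf)^2\big]$.

We use the following fluctuation–dissipation theorem.

THEOREM 10 ([11, 13]). *Let $d\ge3$ and $0<\rho<1$, and let $w$ be a local function of degree at least two. Then $\|w\|_{-1}<\infty$, and there are local functions $F_j$ of degree at least two such that*

$$\|w+\mathcal GF_j\|_{-1}\to0,\qquad\langle\!\langle w,F_j\rangle\!\rangle\to\lim_{s\downarrow0}\langle\!\langle w,(s-\mathcal G)^{-1}w\rangle\!\rangle.$$

For $w=w_\xi$ the last limit is the one in (2). We also need the bound

$$\|h_\ell\|_{-1}\le C\ell^{1-d/2}.\tag{19}$$

By (14), translation invariance and antisymmetry,

$$\langle\!\langle h_\ell-h_m,f\rangle\!\rangle=-\frac12\sum_iE_\rho\Big[(\eta_0-\eta_{e_i})\Big(\sum_y\Phi_i(y)\bar\eta_{-y}\Big)\sum_x\nabla_{0,e_i}\tau_xf\Big].$$

This is at most $C\ell^{1-d/2}\|f\|_1$ by the Cauchy–Schwarz inequality. Since $\langle\!\langle h_m,f\rangle\!\rangle\to0$ as $m\to\infty$, (19) follows.

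Call a local function $r$ *balanced* if $E_\alpha r=0$ for all $\alpha\in[0,1]$. The next proposition is proved in Section 6.2.

PROPOSITION 11. *Fix $\xi$. Let $r_L$ be balanced functions of a fixed finite set of sites, and suppose that $r_L\to r$.*

(i) *There is a flow $g$ with ${\rm div}\,g=[r_L]_\xi$ and $|g|\le C_r$ everywhere.*

(ii) *If $r$ has degree at least two and $\varepsilon>0$, there is a flow $g$ with ${\rm div}\,g=[r_L]_\xi$ such that $|g|\le C\|r\|_{-1}+\varepsilon$ outside a set of $\mu$-measure $e^{-c_{r,\varepsilon}n}$. The constant $C$ does not depend on $r$.*

PROOF OF LEMMA 2. By Theorem 10, choose $F$ of degree at least two with

$$\|w_\xi+\mathcal GF\|_{-1}\le\varepsilon,\qquad\big|\lambda_\xi^0+4\pi^2\chi^{-1}\langle\!\langle w_\xi,F\rangle\!\rangle-\lambda_\xi\big|\le\varepsilon.$$

Choose also a power of two $\ell$ with $\ell^{1-d/2}\le\varepsilon$.

Let $\sum_xb_x\bar\eta_x$ be the part of $\mathcal GF$ of degree one. The adjoint $\mathcal G^*$ reverses the jumps, so for finitely supported $a$ the part of $\mathcal G^*\sum_xa_x\eta_x$ of degree at least two is $\sum_{x,z}p(z)(a_{x+z}-a_x)\bar\eta_x\bar\eta_{x+z}$. Pair this with $F$, taking first $a_x=1$ and then $a_x=\xi\cdot x$ on a large box. We get

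$$\sum_xb_x=0,\qquad\sum_x(\xi\cdot x)b_x=\chi^{-1}\langle\!\langle w_\xi,F\rangle\!\rangle.$$

Consequently,

$$2\pi iL\Big[\sum_xb_x\bar\eta_x\Big]_\xi=\big(-4\pi^2\chi^{-1}\langle\!\langle w_\xi,F\rangle\!\rangle+O(1/L)\big)Y_\xi.$$

Now let

$$r=w_\xi+\mathcal GF-\sum_xb_x\bar\eta_x-(\xi\cdot v)h_\ell.$$

This function has degree at least two. Since $\sum b_x=0$, the third term is null for $\langle\!\langle\cdot,\cdot\rangle\!\rangle$, and (19) gives $\|r\|_{-1}\le C_\xi\varepsilon$. Let $r_L$ be given by the same formula with the torus versions of $w_\xi$, $F$ and $h_\ell$. Then $r_L\to r$. Moreover $r_L$ is balanced, because $E_\alpha\mathcal GF=0$, and the first and last terms have means $\pm(\xi\cdot v)(\alpha-\rho_L)^2$.

Put $\tilde Y=Y_\xi+2\pi iL^{-1}[F]_\xi$. By (5), $\mathcal L\tilde Y=-(i\omega_\xi+\lambda_\xi)\tilde Y+\mathcal R$, where

$$\mathcal R=\varepsilon_LY_\xi+2\pi iL[r_L]_\xi+2\pi iL(\xi\cdot v)[h_\ell]_\xi+\sum_BO(1)[\bar\eta_B]_\xi.$$

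Here $|\varepsilon_L|\le2\varepsilon$, and the last sum is over a fixed finite family of sets with $|B|\ge2$. It includes the term $2\pi i(i\omega_\xi+\lambda_\xi)L^{-1}[F]_\xi$. Dynkin's formula gives

$$e^{(i\omega_\xi+\lambda_\xi)t}\,\tilde Y(t)=\tilde Y(0)+\int_0^te^{(i\omega_\xi+\lambda_\xi)s}\mathcal R(s)\,ds+M_t$$

with $M$ a martingale. A jump changes $\tilde Y$ by $O(L^{-1}n^{-1/2})$, so $\mathbf E|M_T|^2=O(1)$ for every initial distribution. By Doob's inequality, $\sup_t|M_t|\le\varepsilon\sqrt{S_0}$ w.h.p.

Let $S\le2n/\log L$. We bound the four terms of $\mathcal R$ using, in order, Lemma 6, Proposition 11(ii) with Lemma 7, (17) and (18). Thus, $S$-typically, the integral is at most

$$C_{\xi,T}\big(\varepsilon+|\xi\cdot v|\,\kappa\sqrt S\big)\sqrt S$$

for all $t\le T$. The constant does not depend on $F$ or $\ell$, since the contribution of (18) is $o(\sqrt S)$. Lemma 6 also gives $|Y_\xi|\le C\sqrt S$ and $|\tilde Y-Y_\xi|=o(\sqrt S)$.

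Take $\delta=\varepsilon^2$ and apply the transfer principle. Under either hypothesis of the lemma,

$$\big||Y_\xi(t)|-e^{-\lambda_\xi t}|Y_\xi(0)|\big|\le C_{\xi,T}\,\varepsilon\sqrt{H_0}.$$

Since $|Y_\xi|\le C\sqrt{H_0}$ and $\varepsilon$ was arbitrary, the lemma follows. □

5.2. *Shocks.* When $S\gg L^{d-2}$, the density field approximately solves the inviscid Burgers equation, run at the large speed $\kappa\sqrt S$. It also has a square integrable gradient. We show that these two facts force the modes with $\xi\cdot v\ne0$ to be small.

PROOF OF LEMMA 3. We will choose a small $a>0$, then a large integer $J$, and then a small $\sigma\in(0,\frac14)$. Set $K=\max\{2J,\sigma^{-2}\}$ and $\delta=\sigma^2$. Let $S\ge\delta^{-1}L^{d-2}$ and $R=\sqrt S$, so that $\kappa R\ge1/\sigma$.

On the unit torus $\mathbf R^d/\mathbf Z^d$ define the real functions

$$U(y)=R^{-1}\sum_{|\zeta|\le K}Y_\zeta e^{2\pi i\zeta\cdot y},\qquad W=\Theta*U,$$

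where $\Theta$ is the product Fejér kernel of order $J$. Recall that $\Theta$ is a probability density whose Fourier coefficients lie in $[0,1]$ and vanish for $|\zeta|>J$. Its first absolute moment $\beta_J$ tends to $0$ as $J\to\infty$. We take $J$ large enough that $\hat\Theta(\xi)\ge\frac12$. Write $\partial_v=v\cdot\nabla$.

*Step 1: The gradient.* We claim that $S$-typically

$$\int_0^T\|\nabla U\|_{L^2}^2\,dt\le C_T,\tag{20}$$

with $C_T$ independent of $K$. Let $\phi$ be the projection of $\bar\eta$ onto the frequencies $|\zeta|\le K$. The projection commutes with the lattice Laplacian, so

$$Q:=L^2\sum_{e=\{x,y\}}(\phi_x-\phi_y)^2=L^2\sum_{e=\{x,y\}}(\phi_x-\phi_y)(\eta_x-\eta_y).$$

Parseval's identity gives $Q\ge cS\|\nabla U\|_{L^2}^2$.

Let $g_e$ be $\eta_x-\eta_y$ times the average of $L(\phi_x-\phi_y)$ over the two configurations $\eta$ and $\eta^e$. This is a flow. The exchange alters $L(\phi_x-\phi_y)$ by at most $C_K/(Ln)$, so $L\,{\rm div}\,g\ge Q-C_K$ and $|g|^2\le2Q+C_K$. Applying Lemma 7 to a small constant multiple of $g$, we see that $cQ-C_K$ is admissible. Now (11) gives (20).

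*Step 2: The equation.* We claim that for $0<|\zeta|\le J$,

$$\mathcal LY_\zeta=-i\omega_\zeta Y_\zeta+\kappa S\,\widehat{\partial_v(U^2)}(\zeta)+L\,{\rm div}\,g^\zeta+\mathcal R_\zeta,\tag{21}$$

where $g^\zeta$ is a flow and, $S$-typically, throughout $[0,T]$,

$$|g^\zeta|\le C_J\sigma\kappa R,\qquad|\mathcal R_\zeta|\le C_J\sigma\kappa S\big(1+\|\nabla U\|_{L^2}^2\big).\tag{22}$$

Let $m$ be the power of two in $[\sigma L,2\sigma L)$. In (5), write

$$w_\zeta=\big(w_\zeta-(\zeta\cdot v)h_1\big)+(\zeta\cdot v)(h_1-h_m)+(\zeta\cdot v)h_m.$$

The first term is balanced. By Proposition 11(i) and Lemma 9, the first two terms give a flow of size at most $C_J(1+\sigma\kappa R)\le2C_J\sigma\kappa R$. For the third, (16) reads

$$L[h_m]_\zeta=\kappa\sum_{\zeta'}\hat q_m(-\zeta')Y_{\zeta'}Y_{\zeta-\zeta'}.$$

Consider first the terms with $|\zeta'|\le K$ and $|\zeta-\zeta'|\le K$. Replacing $\hat q_m$ by $1$ turns them into $\kappa S\,\widehat{U^2}(\zeta)$. By (15), the error is at most $C\sigma\kappa S\|\nabla U\|_{L^2}\|U\|_{L^2}$, and $\|U\|_{L^2}\le\|\nabla U\|_{L^2}$ because $U$ has mean zero. In all the other terms $|\zeta'|>K/2$, so $|\hat q_m|\le1/(\sigma K)\le\sigma$. By Lemma 6 they contribute at most $C\sigma\kappa S$.

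The remaining terms of (5) are at most $C_JR\le C_J\sigma\kappa S$, again by Lemma 6. This proves (21) and (22).

*Step 3: A functional.* For a smooth real function $W$ on the unit torus, and $s>0$, let

$$G(s)=\frac1{is}\int e^{-2\pi i\xi\cdot y}e^{isW(y)}\,dy,\qquad\Psi(W)=\int_a^{1/a}|G(s)|^2\,ds.$$

Since $\xi\ne0$, we have

$$|G(s)|\le1/s,\qquad|G(s)-\hat W(\xi)|\le\tfrac12s\|W\|_{L^2}^2.\tag{23}$$

The derivative of $G(s)$ with respect to $W$ in the direction $f$ is $\int e^{-2\pi i\xi\cdot y}e^{isW}f\,dy$. Hence, uniformly in $W$,

$$0\le\Psi\le C_a,\qquad|\Psi'[f]|\le C_a\|f\|_{L^1},\qquad|\Psi''[f,\tilde f]|\le C_a\|f\|_\infty\|\tilde f\|_\infty.$$

Since $\Psi$ is translation invariant, $\Psi'[\partial_vW]=0$. Next,

$$e^{isW}\partial_v(W^2)=-2i\,\partial_v\partial_s\big(e^{isW}/is\big).$$

Integrating by parts in $y$, the derivative of $G(s)$ in the direction $\partial_v(W^2)$ is $4\pi(\xi\cdot v)\,\partial_sG(s)$. Therefore

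$$\Psi'[\partial_v(W^2)]=4\pi(\xi\cdot v)\big(|G(1/a)|^2-|G(a)|^2\big).\tag{24}$$

*Step 4: Conclusion.* Regard $\Psi(W)$ as a function of $\eta$. A jump changes $W$ by at most $C_J/(RL\sqrt n)$ in the supremum norm. So $\mathcal L\Psi=\Psi'[\mathcal LW]+O(1/S)$, and the martingale $M$ in Dynkin's formula for $\Psi$ has $\mathbf EM_T^2=O(1/S)$. Thus w.h.p. $|M_T|\le1$ for all $S=2^jS_0$ at once, and then

$$\frac1{\kappa R}\Big|\int_0^T\mathcal L\Psi\,dt\Big|\le C_a\sigma.$$

The terms $-i\omega_\zeta Y_\zeta$ in (21) add to $\mathcal LW$ a multiple of $\partial_vW$, on which $\Psi'$ vanishes. Extend $\Psi'$ complex-linearly and put $\gamma_\zeta=\hat\Theta(\zeta)\Psi'[e^{2\pi i\zeta\cdot y}]$. Then

$$\frac{\mathcal L\Psi}{\kappa R}=\Psi'[\Theta*\partial_v(U^2)]+\frac1{\kappa S}\sum_{0<|\zeta|\le J}\gamma_\zeta\big(L\,{\rm div}\,g^\zeta+\mathcal R_\zeta\big)+O(\sigma/S).$$

We have $|\gamma_\zeta|\le C_a$ and $|\nabla_e\gamma_\zeta|\le C_{a,J}/(RL\sqrt n)$. The family $\tilde g_e=(\gamma_\zeta+\frac12\nabla_e\gamma_\zeta)g^\zeta_e$ is a flow, and

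$$L\,|\gamma_\zeta\,{\rm div}\,g^\zeta-{\rm div}\,\tilde g|\le C_{a,J}|g^\zeta|/R.$$

By Lemma 7, (20) and (22), the sum over $\zeta$, with its prefactor, has time integral at most $C_{a,J,T}\,\sigma$, $S$-typically.

It remains to compare $\Theta*\partial_v(U^2)$ with $\partial_v(W^2)$. Their difference at $y$ is

$$2\iint\Theta(z)\Theta(z')\big(U(y-z)-U(y-z')\big)\,\partial_vU(y-z)\,dz\,dz',$$

whose $L^1$ norm is at most $C\beta_J\|\nabla U\|_{L^2}^2$. Combining these estimates with (20), (23) and (24), we get

$$4\pi|\xi\cdot v|\int_0^T|G(a)|^2\,dt\le4\pi|\xi\cdot v|\,Ta^2+C_{a,T}\,\beta_J+C_{a,J,T}\,\sigma.$$

Choose $J$ and then $\sigma$ so that this gives $\int_0^T|G(a)|^2dt\le2Ta^2$.

By Lemma 6, $\|W\|_{L^2}^2\le V_J/S\le C$, with $C$ independent of $J$. So (23) yields $|Y_\xi|/R\le2|\hat W(\xi)|\le2|G(a)|+Ca$, and hence $\int_0^T|Y_\xi|^2dt\le CTa^2S$. Taking $a$ small and using the transfer principle completes the proof. □

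**6. Technical details.** We use two known inequalities. Let $B$ be a rectangular box with sides at most $\ell$, and let $E$ denote expectation under the uniform distribution on configurations with $j$ particles in $B$. Then

$${\rm Var}(u)\le C\ell^2\sum_{e\subset B}E(\nabla_eu)^2\quad\text{for all }j,$$

$${\rm Ent}(u^2)\le C_\alpha\ell^2\sum_{e\subset B}E(\nabla_eu)^2\quad\text{if }0<\alpha\le j/|B|\le1-\alpha.$$

The first is due to Quastel [17] and to Diaconis and Saloff-Coste [2]. The second is the Lee–Yau inequality for the Bernoulli–Laplace model [14], combined with the path comparison of [2, 17].

6.1. *The log Sobolev inequalities.*

PROOF OF PROPOSITION 8. Inequality (12) follows from (4) and the second inequality above, applied to the torus viewed as a box.

For (13), cut the torus into $M^d$ boxes with sides $\lfloor L/M\rfloor$ or $\lceil L/M\rceil$. Let $N_B$ be the number of particles in the box $B$, and let $Z_B=|B|^{-1/2}\sum_{x\in B}\bar\eta_x$. The usual lower bound for binomial probabilities, with relative entropy bounded by the chi-square distance, gives

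$$\mu(N_B=j)\ge\frac1{|B|+1}\exp\Big(-\frac{(j-\rho_L|B|)^2}{\rho_L(1-\rho_L)|B|}\Big).\tag{25}$$

Put $\nu=u^2\mathcal U$. By the chain rule, ${\rm Ent}(u^2)$ is the relative entropy of the vector $(N_B)$ plus the mean conditional entropy given this vector.

The probability of a possible value of $(N_B)$ is at least as large under $\mathcal U$ as under $\mu$. So by (25) the first part is at most $C\sum_B\nu[Z_B^2]+M^d\log(n+1)$.

Given $(N_B)$, the measure $\mathcal U$ is a product over the boxes, so the second part is at most the sum of the mean entropies in the individual boxes. If the density in $B$ lies in $[\rho/2,(1+\rho)/2]$, we use the log Sobolev inequality in $B$. Otherwise we bound the entropy in $B$ by $|B|\log2\le CZ_B^2$ times the conditional mean of $u^2$. Altogether,

$${\rm Ent}(u^2)\le CM^{-2}\mathcal E(u)+C\sum_B\nu[Z_B^2]+M^d\log(n+1).$$

Now $Z_B=\bar\eta\cdot b_B$, where the vectors $b_B=|B|^{-1/2}\mathbf 1_B$ are orthonormal. Let $\Pi$ be the projection onto the frequencies $|\xi|\le K$. Bessel's inequality gives $\sum_B(\bar\eta\cdot\Pi b_B)^2\le V_K$. As in (15), $\|(1-\Pi)b_B\|_2^2\le CM/K$. Hoeffding's inequality and the entropy inequality with respect to $\mu$ therefore give

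$$\nu\big[(\bar\eta\cdot(1-\Pi)b_B)^2\big]\le\frac{CM}K\big({\rm Ent}(u^2)+\log L\big).$$

Choose $M$ with $CM^{-2}\le\varepsilon/2$. Then choose $K$ so large that these last terms contribute at most $\frac12({\rm Ent}(u^2)+\log L)$ in total. Rearranging gives (13). □

6.2. *Flows of small energy.*

PROOF OF PROPOSITION 11. Let $\gamma(x)=(1-\|x\|_\infty/m)_+$ and $\Lambda=\{-2m,\dots,2m\}^d$, and put

$$\bar r=\sum_x\gamma(x)\tau_xr\Big/\sum_x\gamma(x).$$

For large $m$ this is a balanced function of the sites in $\Lambda$, so it has mean zero given the number of particles in $\Lambda$. Hence there is a unique $\phi$, also with conditional mean zero, such that $\sum_{e\subset\Lambda}\nabla_e\phi=\bar r$. Define $\bar r_L$ and $\phi_L$ from $r_L$ in the same way. For fixed $m$ we have $\phi_L\to\phi$ and $[\bar r_L]_\xi=(1+O(1/L))[r_L]_\xi$. So it suffices to treat $[\bar r_L]_\xi$.

This field is the divergence of the flow

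$$g_e=n^{-1/2}\sum_{x:\ e-x\subset\Lambda}c_\xi(x)\,\tau_x(\nabla_{e-x}\phi_L),$$

and the Cauchy–Schwarz inequality gives

$$|g|^2\le|\Lambda|\cdot\frac1n\sum_x\tau_x\sum_{e\subset\Lambda}(\nabla_e\phi_L)^2.$$

This proves (i). Put $\mathcal D=\sum_{e\subset\Lambda}E_\rho(\nabla_e\phi)^2$. By the bounded differences inequality, the right-hand side is at most $|\Lambda|\mathcal D+\varepsilon^2/2$ outside a set whose $\mu$-measure is exponentially small in $n$. So (ii) will follow from

$$\limsup_{m\to\infty}m^d\mathcal D\le C\|r\|_{-1}^2.\tag{26}$$

Expand functions in the orthonormal basis $\chi^{-|A|/2}\bar\eta_A$, writing $\phi_A$ for the coefficients of $\phi$. Then

$$\mathcal D=\sum_{e\subset\Lambda}\sum_A(\phi_{A^e}-\phi_A)^2,\qquad\sum_A\phi_A^2\le Cm^2\mathcal D,$$

where the inequality is the variance bound quoted above. Define $\psi$ by $\psi_A=\gamma(A)\phi_A$, where $\gamma(A)=\min_{x\in A}\gamma(x)$ and $\gamma(\varnothing)=0$.

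Suppose that $\gamma(A^e)>\gamma(A)$. Then $\gamma$ has a unique minimizer in $A$, the edge $e$ contains it, and $\gamma(A^e)-\gamma(A)\le1/m$. For each $A$ there are at most $2d$ such edges, and for them

$$|\psi_{A^e}-\psi_A|\le|\phi_{A^e}-\phi_A|+|\phi_A|/m.$$

If $\gamma(A^e)=\gamma(A)$, the same bound holds without the last term. Edges not contained in $\Lambda$ do not affect $\psi$. Hence $\sum_eE_\rho(\nabla_e\psi)^2\le C\mathcal D$, and by the Cauchy–Schwarz inequality $\|\psi\|_1^2\le Cm^d\mathcal D$.

Since $\mathcal D=-2E_\rho[\phi\bar r]$ and $|\gamma(x)-\gamma(B+x)|\le C_r/m$ whenever $r_B\ne0$, we obtain

$$cm^d\mathcal D\le\Big|\sum_{B,x}r_B\,\gamma(x)\,\phi_{B+x}\Big|\le|\langle\!\langle r,\psi\rangle\!\rangle|+C_rm^{d/2-1}\max_{B:\,r_B\ne0}\Big(\sum_{\|x\|_\infty\le m+C_r}\phi_{B+x}^2\Big)^{1/2}.$$

Each $B$ that occurs here has $|B|\ge2$. So for any $j$ there are $j$ sets of the same size as $B$, no two of which are translates, and each can be reached from $B$ by finitely many exchanges. Comparing $B+x$ with the translates of these sets by $x$ and averaging, we get for large $m$

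$$\sum_{\|x\|_\infty\le m+C_r}\phi_{B+x}^2\le\frac2j\sum_A\phi_A^2+C_{r,j}\mathcal D.$$

As $j$ is arbitrary, the left-hand side is $o(m^2)\mathcal D$. Thus

$$cm^d\mathcal D\le\big(C\|r\|_{-1}+o(1)\big)(m^d\mathcal D)^{1/2},$$

which is (26). □

**7. Lower bounds.** The error in Lemma 2 is proportional to the information, so the lemma is useful only while the slow modes carry a fixed fraction of the information. We show that this condition persists. There are two cases, one for each term on the left of (3).

- *Case 1.* Choose $\xi$ with $\lambda_\xi=\lambda$, and let $R^2=L^{d-2}/\log L$.
- *Case 2*, when $\lambda_\perp<\infty$. Choose $\xi$ with $\xi\cdot v=0$ and $\lambda_\xi=\lambda_\perp$, and let $R^2=n/\log^2L$.

In both cases, define $X$ and $X^\perp$ with $\theta=\lambda_\xi$.

Let $B=\{x:\cos(2\pi\xi\cdot x/L)>0\}$. Start from $\mathcal U$ conditioned to have $\lfloor\rho_L|B|+R\sqrt n\rfloor$ particles in $B$. The bound (25), applied to $B$ and to its complement, gives $H_0\le CR^2$. Under this initial law, ${\rm Re}\,Y_\xi$ has mean $(4/\pi+o(1))R$ and variance $O(1)$. So with probability $1-o(1)$,

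$$|Y_\xi(0)|^2\ge R^2/4\qquad\text{and}\qquad H_0\le\Gamma|Y_\xi(0)|^2,$$

where $\Gamma$ is a constant that we take to be at least $2C_1$.

Fix $T\ge2C_0$ large enough for Lemma 4, and let $\beta=e^{-2\theta T}$. For the rest of the proof, the subscript $j$ refers to time $jT$, with $j=O(\log L)$. We work on an event of probability $1-o(1)$ on which all the estimates used below hold at every step. By (7), $H_{j+1}\le\max\{S_0,H_j/2\}$. In particular, $H_j$ is nonincreasing and stays below $n/\log L$.

By Lemma 2, we can decrease the $\delta$ of Lemma 4 so that

$$H_j\le\delta L^{d-2}\ \text{ and }\ H_j\le\Gamma X_j\quad\Longrightarrow\quad X_{j+1}\ge\tfrac12\beta X_j.\tag{27}$$

With $\delta$ now fixed, put $j_0=1+\lceil2\log_2(1/\delta)\rceil$ and $\Gamma'=\Gamma(2/\beta)^{j_0}$. For modes orthogonal to $v$, Lemma 2 allows any tolerance without a further change of $\delta$. So we also have

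$$H_j\le\Gamma'X_j^\perp\quad\Longrightarrow\quad X_{j+1}^\perp\ge\tfrac12\beta X_j^\perp.\tag{28}$$

Let $j_*$ be the largest integer with $(\beta/2)^{j_*}R^2/4\ge S_0$. We claim that

$$X_j\ge(\beta/2)^jR^2/4\qquad\text{for all }j\le j_*.\tag{29}$$

*Proof of (29) in Case 1.* Here $H_j\le\delta L^{d-2}$ for all $j$. Suppose that (29) and $H_j\le\Gamma X_j$ hold at some $j<j_*$. By (27), the bound (29) holds at $j+1$, and so $X_{j+1}\ge S_0$. Then (9) gives

$$H_{j+1}\le\tfrac14\beta\Gamma X_j+C_1X_{j+1}\le(\tfrac12\Gamma+C_1)X_{j+1}\le\Gamma X_{j+1}.$$

The claim follows by induction.

*Proof of (29) in Case 2.* Since $X\ge X^\perp$, we may follow $X^\perp$. While $H_j\ge\delta^{-1}L^{d-2}$, run the same induction with (10) and (28) in place of (9) and (27). It preserves $H_j\le\Gamma X_j^\perp$, together with the bound (29) for $X^\perp_j$.

There are then at most $j_0$ steps with $\delta L^{d-2}<H_j<\delta^{-1}L^{d-2}$. In each of them the ratio $H_j/X_j^\perp$ grows by a factor of at most $2/\beta$. It therefore stays at most $\Gamma'$, and (28) continues to apply.

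Finally, suppose that $j<j_*$, that $H_j\le\delta L^{d-2}$ and $H_j\le\Gamma'X_j^\perp$, and that $X_j^\perp$ satisfies (29). By (28), $X^\perp_{j+1}$ also satisfies (29). If $H_{j+1}\le\Gamma X_{j+1}$, the induction of Case 1 takes over from step $j+1$. If not, then $C_1X_{j+1}\le\frac12H_{j+1}$, and (9) and (28) give

$$H_{j+1}\le\tfrac12\beta H_j\le\Gamma'X_{j+1}^\perp.$$

The same hypotheses then hold at step $j+1$. This proves (29).

Thus $X(j_*T)\ge S_0$ with probability $1-o(1)$, whereas $\mathcal U[X]=O(1)$. So the distance to $\mathcal U$ at time $j_*T$ tends to $1$. By convexity, the same is true for some deterministic starting configuration. Finally,

$$j_*T=(1-o(1))\,\frac{\log R^2}{2\theta+T^{-1}\log2}.$$

Since $T$ can be taken arbitrarily large, Case 1 gives the lower bound $(d-2)/2\lambda$ in (3), and Case 2 gives $d/2\lambda_\perp$. This completes the proof of Theorem 5. □

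## REFERENCES

[1] Chen, J. P. (2026). Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304.

[2] Diaconis, P. and Saloff-Coste, L. (1993). Comparison theorems for reversible Markov chains. *Ann. Appl. Probab.* **3** 696–730.

[3] Diaconis, P. and Saloff-Coste, L. (1996). Logarithmic Sobolev inequalities for finite Markov chains. *Ann. Appl. Probab.* **6** 695–750.

[4] Esposito, R., Marra, R. and Yau, H.-T. (1994). Diffusive limit of asymmetric simple exclusion. *Rev. Math. Phys.* **6** 1233–1267.

[5] Grunewald, N., Otto, F., Villani, C. and Westdickenberg, M. G. (2009). A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. *Ann. Inst. H. Poincaré Probab. Statist.* **45** 302–351.

[6] Hermon, J., Kozma, G. and Salez, J. (2026). Universality of cutoff for the exclusion process. arXiv:2609.31187.

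[7] Jara, M. and Menezes, O. (2018). Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.

[8] Kipnis, C. and Landim, C. (1999). *Scaling Limits of Interacting Particle Systems.* Springer, Berlin.

[9] Labbé, C. and Lacoin, H. (2019). Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. *Ann. Probab.* **47** 1541–1586.

[10] Lacoin, H. (2016). The cutoff profile for the simple exclusion process on the circle. *Ann. Probab.* **44** 3399–3430.

[11] Landim, C., Olla, S. and Varadhan, S. R. S. (2004). On viscosity and fluctuation-dissipation in exclusion processes. *J. Statist. Phys.* **115** 323–363.

[12] Landim, C., Sued, M. and Valle, G. (2004). Hydrodynamic limit of asymmetric exclusion processes under diffusive scaling in $d\ge3$. *Comm. Math. Phys.* **249** 215–247.

[13] Landim, C. and Yau, H.-T. (1997). Fluctuation–dissipation equation of asymmetric simple exclusion processes. *Probab. Theory Related Fields* **108** 321–356.

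[14] Lee, T.-Y. and Yau, H.-T. (1998). Logarithmic Sobolev inequality for some models of random walks. *Ann. Probab.* **26** 1855–1873.

[15] Lions, P.-L., Perthame, B. and Tadmor, E. (1994). A kinetic formulation of multidimensional scalar conservation laws and related equations. *J. Amer. Math. Soc.* **7** 169–191.

[16] Morris, B. (2006). The mixing time for simple exclusion. *Ann. Appl. Probab.* **16** 615–635.

[17] Quastel, J. (1992). Diffusion of color in the simple exclusion process. *Comm. Pure Appl. Math.* **45** 623–679.

[18] Schmid, D. and Sly, A. (2022). Mixing times for the TASEP on the circle. arXiv:2203.11896.

[19] Wilson, D. B. (2004). Mixing times of lozenge tiling and card shuffling Markov chains. *Ann. Appl. Probab.* **14** 274–325.

[20] Yau, H.-T. (1997). Logarithmic Sobolev inequality for generalized simple exclusion processes. *Probab. Theory Related Fields* **109** 507–538.
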